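\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\tO}{\widetilde O}
\newcommand{\1}{\mathbf 1}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Var}{Var}

\title{The velocity of the $L$-branching Brownian motion\\ up to order $L^{-3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The $L$-branching Brownian motion is obtained from a branching Brownian motion by removing every particle that falls a distance $L$ behind the leader. Pain computed its velocity $v_L$ up to an error $o(L^{-2})$. We prove that, for a constant $\kappa$ that we identify,
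\[
v_L=\sqrt2-\frac{\pi^2}{2\sqrt2L^2}+\frac{\pi^2(3\log L+\kappa)}{2L^3}+o\Big(\frac1{L^3}\Big).
\]
The term in $\log L/L^3$ is the correction predicted by Brunet, Derrida, Mueller and Munier. We also show that, on the time scale $L^3$, the front fluctuates according to a L\'evy process with the cumulants that they predicted.
\end{abstract}

\section{Introduction}

In a branching Brownian motion (BBM), particles perform independent standard Brownian motions on the real line, and each of them splits in two at rate 1. The highest particle travels at speed $\sqrt2$, and its law solves the F-KPP equation \cite{McK}. If positions are read as fitnesses, it is natural to add selection and to ask by how much it slows the population down. In the $L$-branching Brownian motion ($L$-BBM), a particle is killed when its distance to the highest living particle reaches $L$. This paper determines the slowdown up to the order at which the microscopic details of this rule become visible.

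\subsection{Statement of the results}

A configuration is a finite nonempty family of real numbers. We write $X^L(t)$ for the configuration of the $L$-BBM at time $t$, and $\P_\xi$ for the law of the process started from $\xi$. Pain \cite[Proposition 1.1 and Theorem 1.2]{Pain} proved that $\max X^L(t)/t$ converges $\P_\xi$-a.s.\ to a constant $v_L$ that does not depend on $\xi$, and that
\begin{equation}\label{pain}
v_L=\sqrt2-\frac{\pi^2}{2\sqrt2L^2}+o\Big(\frac1{L^2}\Big).
\end{equation}
To our knowledge, this estimate has not been improved since. Our main result gives the next two terms.

\begin{thm}\label{main}
There is a constant $\kappa\in\R$ such that, as $L\to\infty$,
\[
v_L=\sqrt2-\frac{\pi^2}{2\sqrt2L^2}+\frac{3\pi^2\log L}{2L^3}+\frac{\pi^2\kappa}{2L^3}+o\Big(\frac1{L^3}\Big).
\]
\end{thm}

Equivalently, $v_L=\sqrt{2-\pi^2/K^2}$ with $K=L+(3\log L+\kappa)/\sqrt2+o(1)$. The constant is
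\begin{equation}\label{kappa}
\kappa=\gamma+\log\frac{2A}{\pi^{5/2}}-b_*.
\end{equation}
Here $\gamma$ is Euler's constant, $A$ is the constant in the survival probability \eqref{bbs} of near-critical BBM with absorption, and $b_*$ is defined in \eqref{bstar}. Informally, $b_*$ is the mean height at which a Brownian motion coming from $+\infty$ first meets the trajectory of the leader. We have no closed form for $A$ or $b_*$.

The proof also describes the fluctuations of the front. Let $\Lambda$ be the centered L\'evy process such that, with $\psi=\Gamma'/\Gamma$,
\begin{equation}\label{levy}
\log\E\,e^{iz\Lambda(1)}=\int_0^\infty(e^{izx}-1-izx)\frac{e^x\,dx}{(e^x-1)^2}=-iz\big(\gamma+\psi(1-iz)\big).
\end{equation}
For $n\ge2$, the $n$-th cumulant of $\Lambda(1)$ is $n!\,\zeta(n)$.

\begin{thm}\label{fluct}
Start the $L$-BBM from the stationary law of the process seen from its maximum, and fix $0<t_1<\dots<t_k$. As $L\to\infty$,
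\[
\Big(\sqrt2\big(\max X^L(t_iL^3)-\max X^L(0)-v_Lt_iL^3\big)\Big)_{i\le k}
\ \xrightarrow{\ \rm law\ }\
\Big(\Lambda\big(\pi^2t_i/\sqrt2\big)+G_i-G_0\Big)_{i\le k},
\]
where $G_0,\dots,G_k$ are independent standard Gumbel variables, independent of $\Lambda$.
\end{thm}

\subsection{Motivations}

Brunet and Derrida \cite{BD} predicted that a front of F-KPP type made of $N$ particles is slowed down by an amount of order $(\log N)^{-2}$, and explained this by a deterministic cut-off. Brunet, Derrida, Mueller and Munier \cite{BDMM} then argued that the next correction is due to rare particles that run far ahead of the others. In our units, they conjectured that the velocity is
\begin{equation}\label{bdmm}
\sqrt2-\frac{\pi^2}{\sqrt2\,\big(\log N+(3+o(1))\log\log N\big)^2},
\end{equation}
and that the $n$-th cumulant of the position grows at rate $2\pi^2n!\,\zeta(n)2^{-n/2}(\log N)^{-3}$. The $L$-BBM is one of the models that they introduced for this theory, with $\log N=\sqrt2L$. Theorem \ref{main} proves \eqref{bdmm} for this model. Theorem \ref{fluct} recovers the predicted cumulants as those of the scaling limit. It does not address the cumulants as $t\to\infty$ with $L$ fixed.

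The first correction was proved by B\'erard and Gou\'er\'e \cite{BG} for branching random walks in which the $N$ highest particles are kept. Mueller, Mytnik and Quastel \cite{MMQ} proved it for the noisy F-KPP equation, with an error $O(\log\log N/\log^3N)$. The length $\log N+3\log\log N$ appears in the work of Berestycki, Berestycki and Schweinsberg \cite{BBS13} on BBM with absorption. It also appears in that of Maillard \cite{Mai}, who obtained the L\'evy process \eqref{levy}, up to a drift, as the limit of the $N$-BBM on the time scale $\log^3N$. These two papers and \cite{Pain} are the closest to ours. The first two start from well-prepared configurations and consider times of order $\log^3N$, whereas a velocity requires $t\to\infty$ first. Large deviations of the $L$-BBM were studied by Derrida and Shi \cite{DS}.

\subsection{Proof overview and organization of the paper}

The $L$-BBM has no branching property and no known monotonicity. Moreover, its killing barrier copies the motion of a single particle, so it fluctuates by amounts of order 1, and these fluctuations affect $\kappa$.

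We work in the stationary regime. There, the velocity is the mean increment per unit time of any reasonable notion of position. We use the logarithm of the functional $Z$ of \cite{BBS13}, over a time $T$ slightly shorter than $L^3$. Rough estimates show that the barrier moves only by a power of $\log L$ during this time, in a suitable frame. The $L$-BBM then lies between two BBMs in almost identical strips, a comparison in the spirit of \cite{Pain}. This gives the local law of the leader. The leader and the particles that are about to be killed descend from different halves of the population, and so they are conditionally independent. We can therefore compute how much mass is killed, and where. Finally, a multiplicative martingale \cite{Nev,HHK} turns this information into the Laplace transform of $Z$ at time $T$. The martingale accounts for the particles that run far ahead, so we never have to follow them.

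Section \ref{s2} collects estimates on processes without interaction. Section \ref{s3} contains the rough estimates, and Section \ref{s4} the proofs of the theorems.

\medskip
From now on we multiply space by $\sqrt2$ and time by $2$. Particles then branch at rate $1/2$, the killing distance is $\ell=\sqrt2L$ and the velocity is $v=v_L/\sqrt2$. We take $\ell$ large and set
\begin{gather*}
g=\log^2\ell,\qquad H=\log^3\ell,\qquad a=\ell+5H,\qquad \omega=\pi/a,\qquad\mu=\sqrt{1-\omega^2},\\
t_0=\ell^2H,\qquad T=\ell^{3-1/10},\qquad \delta=\pi^2T/\ell^3=\pi^2\ell^{-1/10}.
\end{gather*}
Unless otherwise stated, \emph{all particles have drift $-\mu$}. The $L$-BBM is embedded in a BBM without selection, called the \emph{free} BBM, with filtration $(\cF_t)$. The \emph{mass} of a particle at $x$ is $e^{\mu x}$. For $I=(y_-,y_+)$, let
\[
h_I(x)=\frac{|I|}\pi\sin\Big(\frac{\pi(x-y_-)}{|I|}\Big)\1_I(x).
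\]
This lies between $\frac2\pi d(x,I^c)$ and $d(x,I^c)$, and it is Lipschitz in $(y_-,y_+)$ with an absolute constant. For a configuration $\xi$ with maximum $M$, put
\[
W=\sum_ie^{\mu\xi_i},\quad Z=\sum_ie^{\mu\xi_i}\big(1+h_{(M-\ell,M)}(\xi_i)\big),\quad R=\log W-\mu M,\quad\Phi=\frac{\log Z}\mu.
\]
Then $R\ge0$ and $0\le\mu(\Phi-M)\le R+\log\ell$. We call $\xi$ \emph{regular} if $W\le\ell^{-1/2}Z$. We write $M_t,W_t,Z_t,R_t,\Phi_t$ for the values of these functionals on the $L$-BBM at time $t$.

The letters $c,C$ denote positive constants, and $B$ is a standard Brownian motion, started at $x$ under $\mathrm P_x$. We write $\tO(x)$ for $O(x\log^C\ell)$. A quantity is \emph{negligible} if it is $O(\ell^{-p})$ for every $p$, and an event is negligible if its probability is.

\section{Some useful results}\label{s2}

\subsection{Standard branching Brownian motion}

We use the classical moment formulas in the following form. Start the free BBM from one particle at $x$ and stop each lineage at a bounded stopping time $\tau$ of its own path. For a nonnegative functional $f$ of the stopped path, the many-to-one lemma and Girsanov's theorem give
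\begin{equation}\label{m1}
\E_x\sum_ue^{\mu X_u(\tau)}f(X_u)=e^{\mu x}\,\mathrm E_x\big[e^{\omega^2\tau/2}f(B)\big].
\end{equation}
Let $S=\sum_u\varphi_u$ be a sum of nonnegative terms over the stopped particles, and let $m(t,z)$ be the mean contribution to $S$ of a particle that is at $z$ and not yet stopped at time $t$. Then
\begin{equation}\label{m2}
\E_xS^2=\E_x\sum_u\varphi_u^2+\int_0^\infty\E_x\sum_{u\text{ not stopped at }t}m(t,X_u(t))^2\,dt.
\end{equation}

\begin{lem}\label{reach}
Let $J=(y-w,y)$ with $\ell/4\le w\le2\ell$, let $x\in[y-w+1,y-1]$ and let $1\le t\le3\ell^2$. Suppose that $x=y-1$ or $t\ge\ell^2$. With probability at least $c\ell^{-8}e^{\mu(x-y)}$, a particle at $x$ has a free descendant in $[y-2,y]$ at time $t$ whose path has stayed in $J$.
\end{lem}

\begin{proof}
Let $N$ count these descendants. In both cases, a Brownian motion from $x$ stays in $J$ and ends in $[y-2,y]$ with probability at least $c\ell^{-3}$. So $\E N\ge c\ell^{-3}e^{\mu(x-y)}$ by \eqref{m1}. Since $m(s,z)\le Ce^{\mu(z-y)}\le C$, \eqref{m2} gives $\E N^2\le C\ell^2e^{\mu(x-y)}$. Now use $\P(N\ge1)\ge(\E N)^2/\E N^2$.
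\end{proof}

Let $M^0_t$ be the maximum of the free BBM \emph{with drift $-1$} started from one particle at 0. For $S\ge0$ and a continuous function $f:[0,S]\to\R$, define
\[
U_f(r,x)=\P\big(\exists s\in[0,S]:M^0_{r+s}\ge x+f(s)\big).
\]
For $S=0$ the next lemma is known \cite{Bra83,ABK,Cha}. We need it for trajectories, so we give a proof.

\begin{lem}\label{kpp}
There is $K(f)\in(0,\infty)$ such that, as $r\to\infty$,
\begin{equation}\label{kpp1}
U_f(r,x)\sim K(f)\,r^{-3/2}xe^{-x-x^2/2r},
\end{equation}
uniformly for $x/\sqrt r$ in compact subsets of $(0,\infty)$. Moreover, for large $r$ and all $x\le r$,
\begin{equation}\label{kpp2}
U_f(r,x)\le C_f\,r^{-3/2}(|x|+\log^6r)\,e^{-x-x_+^2/8r}.
\end{equation}
\end{lem}

\begin{proof}
Constants may depend on $f$. Bramson \cite[Proposition 3]{Bra78} proved that $\P(M^0_t\ge z-\frac32\log t)\le C(1+z)^2e^{-z}$ for $t\ge4$ and $0\le z\le\sqrt t$. For $z\ge\sqrt t$, the first moment bounds this probability by $t^{3/2}e^{-z}\le z^3e^{-z}$. Following one descendant of a particle that reaches the curve, we see that $U_f(t,y)\le C\P(M^0_{t+S+4}\ge y+\min f)$. Hence, for all $t\ge0$ and $y\in\R$,
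\begin{equation}\label{bram}
U_f(t,y)\le C(1+z_+)^3e^{-z_+},\qquad z=y+\tfrac32\log(1+t).
\end{equation}
This proves \eqref{kpp2} for $x\le\log^2r$.

By McKean's representation, $U=U_f$ solves $\partial_tU=\frac12\partial_y^2U+\partial_yU+\frac12U(1-U)$. So $w=e^yU$ solves $\partial_tw=\frac12\partial_y^2w-\varrho$, with $\varrho=\frac12e^yU^2$. The first moment gives $w(0,y)\le Ce^{-|y|}$, and \eqref{bram} gives
\[
\varrho(t,y)\le\frac{Ce^{-|z|/2}}{(1+t)^{3/2}}\le Ce^{-|y|/2},\qquad\int|y|\varrho(t,y)\,dy\le\frac{C\log(2+t)}{(1+t)^{3/2}}.
\]
Let $\phi_t$ be the heat kernel and $k_t(x,y)=\phi_t(x-y)-\phi_t(x+y)$. By Duhamel's formula,
\[
w(r,x)-w(r,-x)=\int k_r(x,y)w(0,y)\,dy-\int_0^r\!\!\int k_{r-t}(x,y)\varrho(t,y)\,dy\,dt.
\]
Take $x\ge\log^2r$. The term $w(r,-x)\le e^{-x}$ and the region $|y|>x/2$ contribute $O(re^{-x/4})$. For $|y|\le x/2$,
\begin{equation}\label{kt}
|k_t(x,y)|\le C|y|\,x\,t^{-3/2}e^{-x^2/8t}\le C|y|/x^2 .
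\end{equation}
Using the first inequality and splitting the time integral at $r/2$, we obtain $w(r,x)\le C(x+\log r)r^{-3/2}e^{-x^2/8r}+Cre^{-x/4}$. This completes the proof of \eqref{kpp2}. If $x/\sqrt r\to\chi>0$, then $rk_{r-t}(x,y)\to2y\chi\phi_1(\chi)$ for fixed $t,y$. The second inequality in \eqref{kt} and dominated convergence give \eqref{kpp1} with $K(f)=\sqrt{2/\pi}\,(\int y\,w(0,y)\,dy-\iint y\varrho)$, provided this number is positive.

To check positivity, start from $-x$ with $x=\sqrt r$. Let $N$ count the particles in $[-2,0]$ at time $r$ whose path has stayed negative. Then $\E N$ is of order $e^{-x}/r$, and $m(t,-y)\le C(1+y)e^{-y}(1+r-t)^{-3/2}$. By \eqref{kt}, $\int_0^\infty k_t(x,y)(1+y)^2e^{-y}dy\le C/r$ for all $t$. So $\E N^2\le Ce^{-x}/r$ by \eqref{m2}, and $\P(M^0_r\ge x-2)\ge ce^{-x}/r$. Since $U_f(r,\cdot)\ge\P(M_r^0\ge\cdot+f(0))$, we get $K(f)>0$.
\end{proof}

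\subsection{Branching Brownian motion with absorption}

In this subsection only, $a$ is an arbitrary large number and $\mu=\sqrt{1-\pi^2/a^2}$. Let $q_a(x)$ be the survival probability of the BBM with drift $-\mu$ started at $x$ and absorbed at 0. By Harris, Harris and Kyprianou \cite{HHK}, $q_a$ increases from $q_a(0)=0$ to 1 and solves $q''-2\mu q'+q(1-q)=0$. Consequently, the product of $1-q_a(X_u(t))$ over the particles of this process is a martingale. It remains one if particles are frozen at stopping times. Berestycki, Berestycki and Schweinsberg \cite{BBS11} proved that $q_a(a)$ has a positive limit as $a\to\infty$, and that for some $A\in(0,\infty)$
\begin{equation}\label{bbs}
q_a(x)\sim Ae^{\mu(x-a)}h_{(0,a)}(x)\qquad\text{whenever }x=x(a)>0\text{ and }a-x\to\infty.
\end{equation}

\begin{lem}\label{qlem}
There are numbers $A_a\to A$ such that, for large $a$, $x\in[0,a]$ and $y\ge0$,
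\[
q_a(x)=A_ae^{\mu(x-a)}h_{(0,a)}(x)+O\big((1+a-x)^2e^{2\mu(x-a)}\big),\qquad1-q_a(a+y)\le e^{-cy}.
\]
\end{lem}

\begin{proof}
Write $h=h_{(0,a)}$. From \eqref{bbs} and $q_a\le1$ we get $q_a(x)\le C(1+a-x)e^{\mu(x-a)}$ on $[0,a]$. Variation of constants gives
\[
q_a(x)=q_a'(0)e^{\mu x}h(x)+\int_0^xe^{\mu u}h(u)\,q_a(x-u)^2\,du.
\]
The first claim follows with $A_a=q_a'(0)e^{\mu a}$, and taking $x=a/2$ shows that $A_a\to A$. The function $p=1-q_a$ tends to 0 and satisfies $p''-2\mu p'\ge q_a(a)p$ on $[a,\infty)$. The maximum principle gives the second claim as soon as $c^2+2c\le q_a(a)$.
\end{proof}

\subsection{Branching Brownian motion in a strip}

Let $I=(y_-,y_+)$ with $y_-\in\{-\ell-H,-\ell+H\}$ and $y_+\in\{0,H\}$, and consider the free BBM killed outside $I$. Let $S^I_t(f)=\sum_ue^{\mu X_u(t)}f(X_u(t))$ for this process, and let $F^I$ be the mass absorbed at $y_-$ up to time $T+\ell$. The following computations are of the same kind as those in \cite{BBS13,Mai}.

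Let $p_t(x,z)$ be the transition density of $B$ killed outside $I$, and let $j_t(x)$ be the density at time $t$ of its exit through $y_-$, both multiplied by $e^{\omega^2t/2}$. We have $|\omega^2-\pi^2/|I|^2|T=O(H\delta)$. The sine series and the inequality $|\sin n\theta|\le n|\sin\theta|$ therefore give, for $t_0\le t\le2T$,
\begin{equation}\label{heat}
p_t(x,z)=\frac{2\pi^2}{\ell^3}h_I(x)h_I(z)\big(1+\tO(\delta)\big),\qquad j_t(x)=\frac{\pi^2}{\ell^3}h_I(x)\big(1+\tO(\delta)\big).
\end{equation}
For $\ell^2\le t\le2T$, the same expressions are upper bounds up to a constant factor.

\begin{lem}\label{strip}
Start from a regular configuration $\xi$ with $Z=1$ and $M\ge-H$.
\begin{enumerate}
\item[(i)] For $t_0\le t\le T$ and $f\ge0$, $\E S^I_t(f)=(1+\tO(\delta))\,2\pi^2\ell^{-3}\int fh_I$. If moreover $y_+=0$ and $f\le h_I$, then $\Var S^I_t(f)\le C\delta$.
\item[(ii)] $\E F^I=\delta+\tO(\delta^2)$ and $\E|F^I-\delta|\le C\delta^{3/2}$. If $y_+=0$, then $\Var F^I\le C\delta^3$.
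\end{enumerate}
\end{lem}

\begin{proof}
Regularity gives
\begin{equation}\label{init}
\sum_ie^{\mu\xi_i}h_I(\xi_i)=Z+O(HW)=1+\tO(\ell^{-1/2}).
\end{equation}
The first moments now follow from \eqref{m1} and \eqref{heat}. In the case of $F^I$, the times before $t_0$ contribute at most $CW+Ct_0/\ell^3=O(\ell^{-1/2})$.

Let $y_+=0$. Then
\begin{equation}\label{green}
\int_0^{2T}\E\sum_ue^{2\mu X_u(t)}X_u(t)^2\,dt\le C\Big(W+\frac T{\ell^3}\Big)\int_{-\infty}^0|z|^3e^{\mu z}dz\le C\delta.
\end{equation}
Here we bounded the Green function by $2|z|$ for $t\le\ell^2$, and used \eqref{heat} afterwards. In \eqref{m2}, we have $m(s,z)\le Ce^{\mu z}|z|$ for $S^I_t(f)$, because $h_I$ is an eigenfunction. For $F^I$ we have $m(s,z)\le Ce^{\mu z}(|z|/\ell+\delta h_I(z))\le C\delta e^{\mu z}|z|$. The diagonal terms are respectively $O(\ell^{-3})$ and negligible. Summing \eqref{m2} over the independent initial particles and using \eqref{green} gives both variance bounds. This also bounds $\E|F^I-\delta|$ when $y_+=0$. The case $y_+=H$ follows, since $F^{(y_-,H)}-F^{(y_-,0)}$ is nonnegative and has mean $\tO(\delta^2)$.
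\end{proof}

\section{The stationary regime}\label{s3}

Let $\vartheta$ be the first time after one (unscaled) time unit at which the $L$-BBM has a single particle. By \cite[Proposition 3.2]{Pain}, for fixed $\ell$, $\vartheta$ has an exponential tail uniformly in the initial configuration. Seen from its maximum, the process is therefore regenerative. Its stationary law $\nu$ is the normalized occupation measure on $[0,\vartheta)$ of the process started from one particle. As $R$ is at most the logarithm of the size of the free population, $\E_\nu R_0^2<\infty$.

We record two facts that hold for every initial configuration. By \eqref{m1}, $e^{-\omega^2t/2}W_t$ is a supermartingale. Also, branching and killing do not move the maximum, so Tanaka's formula provides a Brownian motion $B'$ such that
\begin{equation}\label{tanaka}
M_t-M_s\ge B'_t-B'_s-\mu(t-s)\qquad\text{for all }s\le t.
\end{equation}
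Since $\mu(M_t-M_0)\le R_0+\log(W_t/W_0)$, the increments of $M$ are integrable under $\P_\nu$. The ergodic theorem, and the stationarity of $R$ and $\Phi-M$, give
\begin{equation}\label{erg}
(v-\mu)t=\E_\nu[M_t-M_0]=\E_\nu[\Phi_t-\Phi_0]=\mu^{-1}\E_\nu\log(W_t/W_0).
\end{equation}

This section is devoted to the following estimates, in which
\[
\cE=\Big\{\sup_{t\le T}|M_t-M_0|\le13g,\ \sup_{t\le T}R_t\le11g\Big\}.
\]

\begin{prop}\label{rough}
Both $\P_\nu(\cE^c)$ and $\E_\nu[|\Phi_T-\Phi_0|;\cE^c]$ are negligible. Moreover, $\nu(\xi\text{ is not regular})=O(\ell^{-1/3})$.
\end{prop}

Let $n=\lceil\ell^2\rceil$. We first show that the maximum does not drop much. As in \cite{Pain}, we let the leader branch for a short time in order to obtain many independent trials.

\begin{lem}\label{drop}
Uniformly in the initial configuration, outside a negligible event, $M_t\ge M_s-g$ for all $0\le s\le t\le2n$.
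\end{lem}

\begin{proof}
Consider a free BBM started at 0 and let $g'=g/10$. Outside a negligible event, it has at least $\ell^9$ particles at time $g'$ (its size is geometric), and no particle goes below $-4g'$ before time $g'+1$ (by the first moment). Fix $t\le2n$. If $t\ge g'+1$, apply Lemma \ref{reach} with $x=y-1$ and $w=\ell/4$ to each particle present at time $g'$. In all cases we find, outside a negligible event, a particle above $-g/2$ at time $t$ whose path has stayed above $-\ell/2$.

Thus, outside a negligible event, for all integers $j\le k\le2n$ the leader at time $j$ has a free descendant above $M_j-g/2$ at time $k$ whose path has stayed above $M_j-\ell/2$. By \eqref{tanaka}, we may also assume that $M$ drops by at most $g/4$ within each interval $[i,i+1]$, $i<2n$. Given $k$, let $j$ maximize $M$ over $\{0,\dots,k\}$. Then $M\le M_j+g/4$ on $[j,k]$, so the descendant is not killed, and $M_k\ge\max_{i\le k}M_i-g/2$. Passing to real times costs at most $g/2$.
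\end{proof}

The next lemma says that a large mass either pushes the maximum up or is lost.

\begin{lem}\label{drift}
Uniformly in the initial configuration, outside a negligible event, $R_{2n}\le\max(R_0-1,8g)$.
\end{lem}

\begin{proof}
Let $M_0=0$. We may assume the conclusion of Lemma \ref{drop} and, by Markov's inequality, that $W_{2n}\le e^gW_0$. If $M$ reaches $4g$ by time $2n$, then $M_{2n}\ge3g$ and $R_{2n}\le R_0-1$. It remains to treat the event $\mathcal A$ that $-g\le M<4g$ on $[0,2n]$.

For an integer $k\le n$, let $V_k$ be the mass of the living particles above $-\ell+4g+1$ at time $k$. Suppose that $M_k<4g$ and $V_k\ge e^{5g}$, and apply Lemma \ref{reach} with $J=(-\ell+4g,4g+2)$. With conditional probability at least $1-\exp(-c\ell^{-8}e^g)$, one of these particles has a free descendant that stays in $J$ and is at least at $4g$ at time $2n$. This cannot happen on $\mathcal A$, because the descendant would be alive. So we may assume that $V_k<e^{5g}$ for all $k\le n$ on $\mathcal A$. By Markov's inequality, we may also assume that the descendants at time $2n$ of the particles counted in $V_k$ have mass at most $e^gV_k$.

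On $\mathcal A$, the ancestors of every other particle alive at time $2n$ lie in $[-\ell-g,-\ell+4g+1]$ at all times $0,1,\dots,n$. By \eqref{m1}, the free particles with this property have expected mass at most $CW_0e^{-c\ell^2/g^2}$. Hence, on $\mathcal A$ and outside a negligible event, $W_{2n}\le(n+1)e^{6g}+e^{-3g}W_0$. Since $M_{2n}\ge-g$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rough}]
We work under $\P_\nu$, with $M_0=0$.

\emph{Step 1: the size of $R$.} We use Kingman's second moment argument for queues \cite{Kin}. Let $y_0=(R_0-8g)_+$ and $y_1=(R_{2n}-8g)_+$. Then $y_1\le(y_0-1)_++\eta$, where $\eta$ equals $1+(R_{2n}-R_0)_+$ on the exceptional event of Lemma \ref{drift} and 0 elsewhere. By \eqref{tanaka} and the supermartingale property, the fourth moment of $(R_{2n}-R_0)_+$ is at most polynomial in $\ell$, uniformly in the initial configuration. So $\sup_\xi\E_\xi\eta^2$ is negligible. Now
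\[
y_1^2\le y_0^2-2(y_0-1)_++2(y_0-1)_+\eta+\eta^2,\qquad\E_\nu y_1^2=\E_\nu y_0^2<\infty.
\]
It follows that
\begin{equation}\label{Rtail}
\E_\nu(R_0-8g-1)_+\ \text{ is negligible.}
\end{equation}
Outside a negligible event, we thus have $R_k\le9g$ at all integer times $k\le T$. By Doob's inequality and \eqref{tanaka}, the event $\{\sup_{t\le T}R_t>11g\}$ is negligible.

\emph{Step 2: confinement of $M$.} Let $\tau$ be the minimum of $T$ and the exit time of $M$ from $(-13g,12g)$. Until time $\tau$, the $L$-BBM is contained in the free BBM killed outside $I=(-\ell-13g,12g+1)$. For the latter, $\sum_ue^{\mu X_u(t)}h_I(X_u(t))$ is a martingale up to a deterministic factor that is $1+o(1)$ on $[0,T]$. Optional stopping gives
\[
\P_\nu(M_\tau=12g,\ R_0\le9g)\le C\ell e^{9g-12\mu g},
\]
which is negligible.

For the exit from below, let $a'=\ell-14g$, $\mu'=\sqrt{1-\pi^2/a'^2}$ and $\theta_t=-\ell+13g+(\mu'-\mu)t$. Note that $|\theta_t-\theta_0|\le1$ on $[0,T]$. Until time $\tau$, the free BBM absorbed on the line $\theta$ is contained in the $L$-BBM. Its martingale $\Pi_t=\prod_u(1-q_{a'}(X_u(t)-\theta_t))$ satisfies $\Pi_0\le1-q_{a'}(a'+g)\le e^{-cg}$, by Lemma \ref{qlem}. On the event $\{M_\tau=-13g,\ R_\tau\le11g\}$, the same lemma gives
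\[
\sum_uq_{a'}(X_u(\tau)-\theta_\tau)\le C\ell e^gW_\tau\le C\ell e^{12g-13\mu g}\le\tfrac12,
\]
so $\Pi_\tau\ge1/2$. This event therefore has probability at most $2e^{-cg}$. Hence $\cE^c$ is negligible.

Next, $|\Phi_T-\Phi_0|\le C(R_0+R_T)+\eta'$, where $\eta'=C(T+|B'_T|+\log_+(W_T/W_0))$ has a second moment at most polynomial in $\ell$. By \eqref{Rtail} and the Cauchy--Schwarz inequality, $\E_\nu[|\Phi_T-\Phi_0|;\cE^c]$ is negligible.

\emph{Step 3: regularity.} Let $t=\ell^{5/3}$ and $Y=e^{-\omega^2t/2}W_t/W_0$. We have $\E_\nu Y\le1$, and $v-\mu=O(\ell^{-2})$ by \eqref{pain}. So \eqref{erg} gives $\E_\nu[Y-1-\log Y]\le Ct/\ell^2$, and therefore $\P_\nu(W_t<W_0/2)\le C\ell^{-1/3}$. By \eqref{m1}, the mass within distance $10\sqrt\ell$ of $\{-\ell,0\}$ at time $t$ has conditional mean at most $CW_0\sqrt{\ell/t}$. It thus exceeds $W_0/4$ with probability $O(\ell^{-1/3})$. Outside these two events and $\cE^c$, half of the mass at time $t$ is at distance at least $5\sqrt\ell$ from $M_t$ and from $M_t-\ell$. Then $Z_t\ge\sqrt\ell\,W_t$, and we conclude by stationarity.
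\end{proof}

\section{Expansion of $v_L$}\label{s4}

We call a configuration $\xi$ \emph{good} if it is regular and
\[
\P_\xi(\cE^c)\le\ell^{-100},\qquad\P_\xi(\text{the configuration at time $T$ is not regular})\le\ell^{-1/6}.
\]
Proposition \ref{rough} and Markov's inequality give
\begin{equation}\label{good}
\nu(\xi\text{ is not good})=O(\ell^{-1/6})=o(\delta/H).
\end{equation}
In the propositions and lemmas of this section, the process starts from a good configuration $\xi$, translated so that $Z_0=1$, and \emph{all estimates are uniform in $\xi$}. Then $-13g\le M_0<0$, so Lemma \ref{strip} applies. On $\cE$, we have $|M_t|<H$ and $|\log Z_t|\le H$ for all $t\le T$.

\subsection{Proof of the theorems}

We deduce both theorems from two propositions, which are proved in the following subsections. The first one locates the leader around
\[
c_\ell=\log(\sqrt2\,\pi^{5/2})-3\log\ell.
\]

\begin{prop}\label{tip}
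Uniformly in $t\in[2t_0,T-\ell]$ and $y\in[0,2H]$:
\begin{enumerate}
\item[(a)] $\P_\xi(\sup_{[t,t+1]}M\ge c_\ell+y)\le Ce^{-y}+O(\ell^{-100})$;
\item[(b)] $\P_\xi(M_t\le c_\ell-y)\le Ce^{-y}+\tO(\delta)$;
\item[(c)] for each continuous $f:[0,S]\to\R$, $\P_\xi(\forall s\le S,\ M_{t+s}<c_\ell+f(s))\to e^{-K(f)}$.
\end{enumerate}
\end{prop}

The second one describes the displacement of the front during the time $T$. It involves the constant
\begin{equation}\label{bstar}
b_*=\lim_{x\to\infty}b(x),\qquad b(x)=x-\mathrm E_x\Big[B_{x^4}\exp\big(-K(B|_{[0,x^4]})\big)\Big].
\end{equation}
The existence of this limit is part of Lemma \ref{hit}.

\begin{prop}\label{block}
Let $d=\delta(5H+c_\ell+b_*-\log A)$. Then, locally uniformly in $z\in\R$,
\[
\E_\xi[\log Z_T;\cE]=-d+\gamma\delta+o(\delta),\qquad
\E_\xi Z_T^{iz}=1-iz\big(d+\delta\psi(1-iz)\big)+o(\delta).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
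Take $t=T$ in \eqref{erg}. The event $\cE^c$ contributes a negligible amount to $\E_\nu[\Phi_T-\Phi_0]$. On $\cE$ we have $|\Phi_T-\Phi_0|\le H$, so by \eqref{good} the configurations that are not good contribute $o(\delta)$. Proposition \ref{block} then gives
\begin{equation}\label{vT}
(v-\mu)T=-d+\gamma\delta+o(\delta).
\end{equation}
Since $\mu=1-\pi^2/2\ell^2+5H\pi^2/\ell^3+o(\ell^{-3})$, the terms in $H$ cancel:
\[
v=1-\frac{\pi^2}{2\ell^2}+\frac{\pi^2}{\ell^3}\Big(3\log\ell+\gamma+\log\frac A{\sqrt2\,\pi^{5/2}}-b_*+o(1)\Big).
\]
With $v_L=\sqrt2v$ and $\ell=\sqrt2L$, this is the theorem, and $\kappa$ is given by \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fluct}]
After rescaling, the observation times are $s_0=0$ and $s_i=t_i\ell^3/\sqrt2$. By stationarity we may add a common number to them. We choose it so that each $s_i$ is at distance at least $T/(4k+4)$ from $T\mathbb Z$. Let
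\[
j_i=\lfloor s_i/T\rfloor,\qquad \Delta_j=\Phi_{(j+1)T}-\Phi_{jT}-(v-\mu)T,\qquad G_i^\ell=M_{s_i}-\Phi_{j_iT}-c_\ell.
\]
The $i$-th coordinate in the theorem equals $\sum_{j_0\le j<j_i}\Delta_j+G_i^\ell-G_0^\ell+o(1)$, and $(j_i-j_0)\delta\to\pi^2t_i/\sqrt2$.

Suppose that the configuration at time $jT$ is good. By Proposition \ref{block} and \eqref{vT},
\[
\E[e^{iz\Delta_j}\mid\cF_{jT}]=1-iz\delta\big(\gamma+\psi(1-iz)\big)+o(\delta).
\]
If $j=j_i$, Proposition \ref{tip}(c) with $S=0$ shows that the conditional distribution function of $G_i^\ell$ converges to $y\mapsto\exp(-K(0)e^{-y})$. This is a Gumbel law up to a shift, and the shift cancels in $G_i^\ell-G_0^\ell$.

The finitely many terms $\Delta_{j_i}$ tend to 0 in probability and can be dropped. Each block $[jT,(j+1)T]$ then carries a single variable, and we compute the joint characteristic function by conditioning backwards, one block at a time. There are $O(1/\delta)$ blocks, and by \eqref{good} each produces an error $o(\delta)$. The result follows from \eqref{levy}.
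\end{proof}

\subsection{Proof of Proposition \ref{tip}}

Let $\varsigma=\inf\{t:|M_t|\ge H\}$, so that $\varsigma>T$ on $\cE$. Until time $\varsigma$, the $L$-BBM contains the BBM in the strip $I_\inn=(-\ell+H,0)$, and it is contained in the BBM in the strip $I_\out=(-\ell-H,H)$. We use the superscripts ``in'' and ``out'' for these two processes.

Put $r=\ell^2/H^2$. For $t\in[2t_0,T]$, let $\widehat M^t$ be the maximum of the free descendants of the living particles that are above $-\ell/2$ at time $t-r$. We claim that, on $\cE$ and outside a negligible event,
\begin{equation}\label{hat}
\widehat M^t=M\qquad\text{on }[t,(t+2\ell)\wedge T].
\end{equation}
Consider the free lineages issued from particles alive at time $t-r$ which, during $[t-r,t+r]$, visit $(-\infty,-\ell/2]$ and later hit $-H$. By \eqref{m1}, their expected number on $\{\varsigma>t-r\}$ is at most $Ce^{H-c\ell^2/r}\,\E S^\out_{t-r}(1)$, which is negligible. Suppose that there is no such lineage and that $\cE$ holds. At a time in the interval \eqref{hat}, the highest free descendant of the population alive at time $t-r$ is above $-H$. Its path has therefore stayed above $-\ell/2$ since time $t-r$. So it is alive and is counted in $\widehat M^t$, which proves the claim.

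It is thus enough to prove the proposition for $\widehat M^t$, on the event $\{\varsigma>t-r\}$. Given $\cF_{t-r}$, the particles that define $\widehat M^t$ evolve independently. Replacing their drift by $-1$ moves their descendants by $O(r/\ell^2)=o(1)$, and $e^{\mu z}\sim e^z$ uniformly for $|z|\le\ell$. So Lemma \ref{kpp} applies. By \eqref{kpp2}, a particle at $z\in(-\ell/2,H)$ has a descendant that reaches the curve $c_\ell+y+f$ during $[t,t+S]$ with probability at most
\begin{equation}\label{one}
C_f\,e^{-y}\ell^3r^{-3/2}e^{\mu z}(|z|+H^2)e^{-z^2/16r}.
\end{equation}

(a) Take $f=0$ on $[0,1]$ and sum \eqref{one} over the outer process. Since $h_{I_\out}(z)\le|z|+H$, Lemma \ref{strip}(i) bounds the mean of this sum by $Ce^{-y}$.

(b) The indicator of $[-2\sqrt r,-\sqrt r]$ is at most $Cr^{-1/2}h_{I_\inn}$. By Lemma \ref{strip}(i), the inner mass in this interval at time $t-r$ has a mean of order $r/\ell^3$ and a variance $O(\delta/r)$. It is therefore at least $cr/\ell^3$ with probability $1-\tO(\delta)$. By \eqref{kpp1}, a particle at a point $z$ of this interval has a descendant above $c_\ell-y$ at time $t$ with probability at least $c\ell^3r^{-1}e^{y+\mu z}$. The probability in (b) is thus at most $\exp(-ce^y)+\tO(\delta)$.

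(c) Fix $\varepsilon>0$. As in (a), the particles outside $J=[-\sqrt r/\varepsilon,-\varepsilon\sqrt r]$ change the probability by at most $C_f\varepsilon+o(1)$. For particles in $J$, the probabilities of reaching the curve tend to 0 uniformly. By \eqref{kpp1}, their sum is equivalent to
\[
K(f)e^{-c_\ell}\sum_ue^{\mu X_u(t-r)}\varphi(X_u(t-r)),\qquad\varphi(z)=r^{-3/2}|z|e^{-z^2/2r}\1_J(z).
\]
The sum over $u$ lies between $S^\inn_{t-r}(\varphi)$ and $S^\out_{t-r}(\varphi)$. Both have mean $(2\pi^2+o(1))\ell^{-3}\int_\varepsilon^{1/\varepsilon}x^2e^{-x^2/2}dx$, and the first has variance $O(\delta r^{-3})=o(\ell^{-6})$. So $\ell^3$ times this sum converges in probability. Since $2\pi^2\ell^{-3}\sqrt{\pi/2}=e^{c_\ell}$, letting $\varepsilon\to0$ proves (c). \qed

\subsection{The killed particles}

We first follow a single Brownian motion until it meets the barrier. Fix an integer $k\in[2t_0,T-3\ell]$ and let $\overline M^k=(-H)\vee\widehat M^k\wedge H$. For $\sigma\in[k,k+1)$, let $\beta_t=\overline M^k_{\sigma+t}-c_\ell$. By \eqref{hat}, the estimates of Proposition \ref{tip} hold for $\beta$ in place of $M-c_\ell$, at all times $t\in[0,\ell]$.

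\begin{lem}\label{hit}
The limit \eqref{bstar} exists and is finite. Let $B$ be independent of $\beta$ and start at $H-c_\ell$, and let $\tau=\inf\{t:B_t\le\beta_t\}$. Then, uniformly in $k$ and $\sigma$,
\[
\P(\tau>\ell)=\tO(\ell^{-1/2}),\qquad\E[B_\tau;\tau\le\ell]\to b_*.
\]
\end{lem}

\begin{proof}
Let $\tau_y$ be the hitting time of $y$ by $B$. Fix $x\ge1$ and let $\tau'=\inf\{t\ge\tau_x:B_t\le\beta_t\}$. Since $|\beta|\le2H$, we have $|B_\tau|,|B_{\tau'}|\le2H$ and $\tau\le\tau'\le\tau_{-2H}$. Moreover $\P(\tau_{-2H}>\ell)=\tO(\ell^{-1/2})$, which gives the first estimate.

Let $\rho$ be either $\tau$ or $\tau'$, and let $y\in[0,2H]$. By independence and (b),
\begin{equation}\label{low}
\P(B_\rho<-y)\le\P(\rho>\tau_{-y})\le\P(\beta_{\tau_{-y}}<-y)\le Ce^{-y}+\tO(\delta).
\end{equation}
Now suppose that $\rho\le\tau_{-y}\wedge\ell$, that $\rho\in[i,i+1]$ and that $B_\rho\in[y+j,y+j+1]$, with $i,j\ge0$ integers. Then $\sup_{[i,i+1]}\beta\ge y+j$, and $B$ visits $[-y,y+j+1]$ during $[i,i+1]\cap[0,\tau_{-y}]$. The expected number of $i$ with the latter property is at most $C(1+y+j)^2$. Indeed, each visit is followed with probability at least $c$ by a unit of time in $(-y-1,y+j+2)$, and the mean time spent there before $\tau_{-y-1}$ is at most $(2y+j+3)^2$. Using independence and (a), and summing over $j\le2H$, we get
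\begin{equation}\label{tail}
\P(|B_\rho|>y)\le C(1+y)^2e^{-y}+\tO(\delta).
\end{equation}
In particular $\E B_\rho^2\le C$, with $C$ independent of $x$.

If $\tau\ne\tau'$, then $B_\tau>x$. Also, by \eqref{low},
\[
\P(\tau'>\tau_x+x^4)\le\P(\tau_{-x}>\tau_x+x^4)+\P(\tau'>\tau_{-x})\le C/x+o(1).
\]
By \eqref{tail} and the Cauchy--Schwarz inequality, $\E[B_\tau;\tau\le\ell]$ is therefore within $Cx^{-1/2}+o(1)$ of
\[
\E[B_{\tau'};\tau'\le\tau_x+x^4]=x-\E[B_{\tau_x+x^4};\tau'>\tau_x+x^4].
\]
The equality is optional stopping, given $\beta$. The last event says that $\beta_{\tau_x+\cdot}$ stays below $f=B_{\tau_x+\cdot}$ on $[0,x^4]$. The path $f$ is independent of $\tau_x$, and (c) is uniform in time. By dominated convergence, the right-hand side tends to $b(x)$. We have shown that
\[
\limsup_{\ell\to\infty}\ \sup_{\xi,k,\sigma}\big|\E[B_\tau;\tau\le\ell]-b(x)\big|\le Cx^{-1/2}.
\]
Hence $|b(x)-b(x')|\le C(x^{-1/2}+x'^{-1/2})$, and the remaining claims follow.
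\end{proof}

Let $\cK$ be the set of particles killed by selection before time $T\wedge\varsigma$, and let $x_u\in[-\ell-H,-\ell+H]$ be the position at which $u\in\cK$ is killed. Define
\[
F=\sum_{u\in\cK}e^{\mu x_u},\qquad D=\sum_{u\in\cK}e^{\mu x_u}(x_u+\ell-c_\ell).
\]

\begin{lem}\label{killed}
We have $\E F=\delta+\tO(\delta^{3/2})$, $\E(F-2\delta)_+=O(\delta^{3/2})$ and $\E D=\delta(b_*+o(1))$.
\end{lem}

\begin{proof}
\emph{Step 1: an upper bound.} Given the history $\mathcal G$ of the $L$-BBM, the particles of $\cK$ start independent free BBMs. A Brownian motion from $x_u$ hits $-\ell-H$ within time $\ell$, and before hitting 0, with probability $1-\tO(\ell^{-1/2})$. So \eqref{m1} gives
\begin{equation}\label{dom}
F\le\big(1+\tO(\ell^{-1/2})\big)\,\E[F^\out\mid\mathcal G].
\end{equation}
By Lemma \ref{strip}(ii) and Jensen's inequality, $\E F\le\delta+\tO(\delta^2)$ and $\E(F-2\delta)_+=O(\delta^{3/2})$.

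\emph{Step 2: particles that are decoupled from the leader.} For an integer $k\in[2t_0,T-3\ell]$, consider the free lineages that
\begin{itemize}
\item stay in $I_\inn$ until a time $\sigma\in[k,k+1)$, at which they exit through $-\ell+H$;
\item are at or below $-\ell/2$ at time $k-r$;
\item hit the curve $\overline M^k-\ell$ during $[\sigma,\sigma+\ell]$, before hitting 0.
\end{itemize}
Stop them when they first hit this curve, and call $\cK_k$ the resulting set of particles. Define $F_k$ and $D_k$ like $F$ and $D$, with $\cK_k$ in place of $\cK$.

The curve $\overline M^k$ is determined by the descendants of particles above $-\ell/2$ at time $k-r$. Given $\cF_{k-r}$, it is therefore independent of the descendants of the other particles. Applying \eqref{m1} given $\cF_{k-r}$ and $\overline M^k$, we find
\[
\E D_k=\int_k^{k+1}\E[Q_\sigma\Psi_\sigma]\,d\sigma,\qquad Q_\sigma=S^\inn_{k-r}\big(j_{\sigma-k+r}\1_{(-\infty,-\ell/2]}\big).
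\]
Here, in the notation of Lemma \ref{hit},
\[
\Psi_\sigma=\E\big[e^{\omega^2\tau/2}B_\tau;\ \tau\le\ell,\ \tau<\tau_{\ell-c_\ell}\,\big|\,\beta\big].
\]
We have $|\Psi_\sigma|\le3H$, and $\E\Psi_\sigma\to b_*$ by that lemma.

Let $y$ denote the distance from $x$ to $-\ell+H$. For $t\in[r,r+1]$ we have $j_t(x)\le Cyr^{-3/2}e^{-y^2/4r}$. This is negligible for $x>-\ell/2$, and it is at most $Cr^{-3/2}h_{I_\inn}(x)$ for $x\le-\ell/2$. By the first bound and the Markov property, $\E Q_\sigma$ equals $\sum_ie^{\mu\xi_i}j_\sigma(\xi_i)$ up to a negligible error. By \eqref{heat} and \eqref{init}, this is $\pi^2\ell^{-3}(1+\tO(\delta))$. By the second bound and Lemma \ref{strip}(i), $\Var Q_\sigma\le C\delta r^{-3}$. Hence
\[
\E|Q_\sigma-\pi^2\ell^{-3}|=\tO(\delta^{1/2}\ell^{-3}),
\]
and $\E D_k=\pi^2\ell^{-3}(b_*+o(1))$. The same computation without the factor $B_\tau$ gives $\E F_k=\pi^2\ell^{-3}(1+\tO(\delta^{1/2}))$. So $F'=\sum_kF_k$ and $D'=\sum_kD_k$ satisfy
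\begin{equation}\label{prime}
\E F'=\delta+\tO(\delta^{3/2}),\qquad\E D'=\delta(b_*+o(1)).
\end{equation}
We also need a crude second moment. The argument for \eqref{dom} applies to $\cK_k$, with the strip $(-\ell-H,0)$ in place of $I_\out$. With Lemma \ref{strip}(ii), it gives $\E F_k^2\le C$, and so $\E F'^2\le CT^2$.

\emph{Step 3: comparison.} Let $\cE'$ be the event that $\cE$ holds and that \eqref{hat} holds at all the integers $k$ above. Then $\P(\cE'^c)\le2\ell^{-100}$, so $\E[F+F';\cE'^c]=O(\delta^{3/2})$ by Steps 1 and 2. On $\cE'$, the sets $\cK_k$ are disjoint subsets of $\cK$. Thus $F'\le F$ and $|D-D'|\le2H(F-F')$ on $\cE'$. Comparing \eqref{prime} with the upper bound of Step 1 gives $\E[F-F';\cE']=\tO(\delta^{3/2})$. Hence \eqref{prime} also holds for $F$ and $D$.
\end{proof}

\subsection{Proof of Proposition \ref{block}}

For $\lambda\in[e^{-2H},H]$, let $\theta_\lambda=-a-\mu^{-1}\log(\lambda/A_a)$. Then $\theta_\lambda<-\ell-H$ and $A_ae^{\mu(x-\theta_\lambda-a)}=\lambda e^{\mu x}$. For a configuration $\zeta$, put
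\[
Y_\lambda(\zeta)=-\sum_i\log\big(1-q_a(\zeta_i-\theta_\lambda)\big),
\]
and let $D_\lambda$ be the same sum over the positions $(x_u)_{u\in\cK}$. No living particle reaches $\theta_\lambda$ before time $\varsigma$. Freezing each particle when it is killed, we obtain from the multiplicative martingale the identity
\begin{equation}\label{mart}
\E\exp\big(-Y_\lambda(X^L(T\wedge\varsigma))-D_\lambda\big)=\exp(-Y_\lambda(\xi)).
\end{equation}

\emph{Step 1: linearization.} Let $\zeta$ be a regular configuration of the $L$-BBM with $|M|\le H$ and $|\log Z|\le H$. We claim that
\begin{equation}\label{lin}
e^{-Y_\lambda(\zeta)}=e^{-\lambda Z}+\tO(\ell^{-1/2}).
\end{equation}
Suppose first that $\lambda Z\le H$. Then $\lambda e^{\mu\zeta_i}\le\lambda W\le H\ell^{-1/2}$, so $\zeta_i-\theta_\lambda\in[0,a]$. By Lemma \ref{qlem}, the $i$-th term of $Y_\lambda$ is $\lambda e^{\mu\zeta_i}(h_{(\theta_\lambda,\theta_\lambda+a)}(\zeta_i)+O(1))$. The endpoints of this interval are within $O(H)$ of $M-\ell$ and $M$. Hence $Y_\lambda=\lambda Z+O(H\lambda W)=\lambda Z+\tO(\ell^{-1/2})$. If $\lambda Z>H$, then $Y_\lambda\ge Y_{H/Z}\ge H-1$ by monotonicity, and both exponentials are negligible. This proves \eqref{lin}.

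For $u\in\cK$ we have $0\le x_u-\theta_\lambda\le CH$. So Lemma \ref{qlem} gives
\[
D_\lambda=\lambda\Big(D+F\big(5H+c_\ell+\log(\lambda/A_a)+O(1/\ell)\big)\Big).
\]
In particular $0\le D_\lambda\le CH^2F$. Set $d'=\E D+\delta(5H+c_\ell-\log A_a)$, which does not depend on $\lambda$. By Lemma \ref{killed},
\begin{equation}\label{EDl}
d'=d+o(\delta),\qquad\E D_\lambda=\lambda(d'+\delta\log\lambda)+\tO(\delta^{3/2}).
\end{equation}

\emph{Step 2: the Laplace transform of $Z_T$.} Since $\xi$ is good, \eqref{mart} and \eqref{lin} give
\begin{equation}\label{lap0}
\E e^{-\lambda Z_T}-e^{-\lambda}=\E\big[e^{-\lambda Z_T}(1-e^{-D_\lambda})\big]+O(\ell^{-1/6}).
\end{equation}
The right-hand side is $\tO(\delta)$. Taking $\lambda=1$ and $\lambda=2$, we get $\E(e^{-Z_T}-e^{-1})^2=\tO(\delta)$. So the event $\mathcal B=\{|Z_T-1|>\delta^{1/3}\}$ has probability $\tO(\delta^{1/3})$. The bound on $\E(F-2\delta)_+$ now implies
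\[
\E[D_\lambda;\mathcal B]=\tO(\delta^{4/3}),\qquad\E\min(D_\lambda,D_\lambda^2)=\tO(\delta^{3/2}).
\]
In the right-hand side of \eqref{lap0}, we may therefore replace $1-e^{-D_\lambda}$ by $D_\lambda$, and then $e^{-\lambda Z_T}$ by $e^{-\lambda}$, at a cost $\tO(\delta^{4/3})$. With \eqref{EDl}, this gives
\begin{equation}\label{lap}
\E e^{-\lambda Z_T}-e^{-\lambda}=\lambda e^{-\lambda}(d'+\delta\log\lambda)+\tO(\delta^{4/3}),
\end{equation}
uniformly in $\lambda\in[e^{-2H},H]$. At $\lambda=H$ it shows that $\E e^{-HZ_T}=\tO(\delta^{4/3})$. By monotonicity, \eqref{lap} thus holds for all $\lambda\ge H$ as well.

\emph{Step 3: inversion.} For $x\in[e^{-H},e^H]$ and real $z\ne0$,
\[
\int_{e^{-2H}}^{e^{2H}}(e^{-\lambda x}-e^{-\lambda})\lambda^{-iz}\,\frac{d\lambda}\lambda=\Gamma(-iz)(x^{iz}-1)+O(e^{-H}).
\]
For $z=0$, the main term is $-\log x$. We apply this to $x=Z_T$ on $\cE$, take expectations and use \eqref{lap}. The error term in \eqref{lap} is multiplied by at most $4H$, so it remains $o(\delta)$. Up to a negligible error, the main term integrates to
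\[
\int_0^\infty e^{-\lambda}\lambda^{-iz}(d'+\delta\log\lambda)\,d\lambda=\Gamma(1-iz)\big(d'+\delta\psi(1-iz)\big).
\]
Both formulas of the proposition follow, because $\psi(1)=-\gamma$, $\Gamma(1-iz)=-iz\,\Gamma(-iz)$ and $1/\Gamma$ is locally bounded. \qed

\end{document}
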